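# The chromatic number of graphs with given maximum degree and clique number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with maximum degree at most $\Delta$ and clique number at most $\omega$, where $2\le\omega\le\Delta$, has list chromatic number $O(\Delta\log\omega/\log\Delta)$. The implied constant is absolute. For every such pair $(\omega,\Delta)$ the bound is best possible up to that constant, even for the ratio $|V|/\alpha$.

## 1. Introduction

How many colors can a graph of maximum degree $\Delta$ and clique number $\omega$ require? For triangle-free graphs, Johansson [J] proved $\chi_\ell=O(\Delta/\log\Delta)$. Molloy [M] obtained the leading constant $1$, and Bernshteyn [B] simplified his proof and extended it to DP-coloring. For general $\omega$, the known bounds were

$$
\chi_\ell=O\Big(\frac{\omega\,\Delta\log\log\Delta}{\log\Delta}\Big)\quad\text{[J, M, B]},\qquad
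\chi_\ell=O\Big(\Delta\sqrt{\frac{\log\omega}{\log\Delta}}\Big)\quad\text{[BKNP]}.
$$

The independent-set version of the second bound is due to Bansal, Gupta and Guruganesh [BGG].

Alon, Krivelevich and Sudakov [AKS] conjectured that $\chi=O_\omega(\Delta/\log\Delta)$. The earlier independent-set conjecture of Ajtai, Erdős, Komlós and Szemerédi [AEKS] was proved in 2026 by OpenAI [O]. Kang [K] refined that proof to give $\alpha=\Omega(n\log d/(\omega d))$ for $n$ vertices and average degree $d$. Davies, Dhawan, Methuku, Nguyen and Seo [DDMNS] then proved $\chi_f=O(\omega\Delta/\log\Delta)$. A factor $\log\omega$ in place of $\omega$ was known under the much stronger hypothesis that every neighborhood is $\omega$-colorable [A, J].

We determine the order of magnitude in the whole range.

**Theorem 1.** There is an absolute constant $C$ such that the following hold for all integers $2\le\omega\le\Delta$.

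(a) Every graph $G$ with maximum degree at most $\Delta$ and clique number at most $\omega$ satisfies
$$\chi_\ell(G)\le C\,\frac{\Delta\log\omega}{\log\Delta}.$$

(b) Some such graph satisfies $\displaystyle \chi(G)\ge\frac{|V(G)|}{\alpha(G)}\ge\frac{\Delta\log\omega}{10\log\Delta}$.

The theorem has three immediate consequences.

* Every $n$-vertex graph with average degree $d\ge2$ and clique number $\omega$ has $\alpha=\Omega\big(n\log d/(d\log\omega)\big)$. To see this, color the vertices of degree at most $2d$, greedily if $\omega>2d$. This improves the dependence on $\omega$ in [K, DDMNS] from linear to logarithmic.
* The Alon–Krivelevich–Sudakov conjecture holds for list coloring, with the optimal dependence on the forbidden clique.
* Bonamy, Kelly, Nelson and Postle [BKNP] asked for the best function $f$ such that $\omega\le\Delta^{1/f(c)}$ forces $\chi_\ell\le\Delta/c$. They placed it between linear and quadratic in $c$. Theorem 1 shows that it is linear.

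We understand that a coloring bound $O_\omega(\Delta/\log\Delta)$ for fixed $\omega$ has also been announced by OpenAI. We have not been able to consult that work, and we claim no priority for fixed $\omega$. Our proof does not cover DP-coloring, and we do not optimize $C$.

**Outline.** We build an independent set while keeping a potential, entropy minus energy, large. Triangles obstruct this. We show that when the potential is locally optimal, many triangles force a dense bipartite piece of weight polynomial in $\omega$.

The main new tool is a comparison inequality for partition functions. It lets us replace the hard constraints on such a piece by soft ones, each costing only $O(\log\omega)$. We later undo these replacements by local resampling. The result is a local algorithm (Sections 2–5).

A fixed-point argument makes the guarantee of this algorithm hold at every vertex (Section 6). A sequential form of the local lemma then lets us assign the colors one at a time (Sections 7 and 8).

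**Sources of ideas.** Potentials of this kind come from Davies [D] and OpenAI [O]. The ideas of deriving an inequality like Lemma 5 from optimality, and of controlling triangles through the entropy of walks, come from [O]. The selection step follows Johansson's weight updates. The proof of Lemma 2 is an interpolation in the style of Slepian's inequality. Section 7 builds on Shearer [S]; see also [HV].

Apart from elementary facts about entropy, we use only Brouwer's fixed-point theorem and the Motzkin–Straus inequality [MS]. The latter says that if a graph on $S$ has clique number at most $r$ and $m\colon S\to[0,\infty)$, then
$$2\sum_{uv\in E}m_um_v\le(1-1/r)\,m(S)^2 .$$

Throughout, $m(S)=\sum_{u\in S}m_u$, logarithms are natural, and $\mathrm H$ denotes Shannon entropy. We also use Gibbs' inequality: for weights $W\ge0$,
$$\mathrm H(X)+\mathbb E\log W(X)\le\log\sum_xW(x),$$
with equality when the law of $X$ is proportional to $W$.

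## 2. Softening hard constraints

A *system* on a finite set consists of activities $\lambda_v\in[0,1]$ and symmetric pair factors $B_{uv}\in[0,1]$. The weight of a subset $X$ and the partition function are
$$W(X)=\prod_{v\in X}\lambda_v\prod_{\{u,v\}\subseteq X}B_{uv},\qquad Z=\sum_XW(X).$$

Fix $r\ge1$ and $0<\delta<1$. To *soften* a pair of disjoint sets $(S,T)$ means to make the replacements
$$\lambda_v\mapsto(1-\delta)\lambda_v\quad(v\in S\cup T),\qquad B_{uv}\mapsto(1-\delta)B_{uv}+\frac{\delta}{2r}\quad(u\in S,\ v\in T).$$

**Lemma 2.** Consider a system on $S\cup T$, where $S$ and $T$ are disjoint. Suppose that each of $S,T$ carries a graph of clique number at most $r$, and that within each of these sets $B$ is $0$ on edges and $1$ on non-edges. The factors between $S$ and $T$ are arbitrary. Then softening $(S,T)$ does not increase $Z$.

*Proof.* Write $1-\delta=e^{-t}$ and regard the softened system as a function of $t\ge0$. Then $\dot\lambda_v=-\lambda_v$, and $\dot B_{uv}=\frac1{2r}-B_{uv}$ for $u\in S$, $v\in T$.

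For a set $X$, put $a=|X\cap S|$ and $b=|X\cap T|$. Put $m_u=\lambda_u\prod_{x\in X}B_{ux}$ for $u\notin X$, and $m_u=0$ for $u\in X$. Since $\partial Z/\partial B_{uv}=\sum_XW(X)m_um_v$, we have
$$\dot Z=\sum_XW(X)\Big(\frac{m(S)m(T)}{2r}-ab-a-b\Big).\tag{1}$$

As $m_u\le1$, the Motzkin–Straus inequality gives
$$m(S)^2\le r\Big(\sum_{u\in S}m_u+\sum_{u,u'\in S,\ u\ne u'}B_{uu'}m_um_{u'}\Big),$$
where the last sum is over ordered pairs. Multiply by $W(X)\frac{b+1}{a+1}$ and sum over $X$. Reindex the two terms on the right by $X\cup\{u\}$ and $X\cup\{u,u'\}$ respectively. This gives
$$\sum_XW(X)\frac{b+1}{a+1}m(S)^2\le r\sum_XW(X)(b+1)\big(\mathbf 1_{a\ge1}+a\mathbf 1_{a\ge2}\big)\le2r\sum_XW(X)\,a(b+1).$$
The symmetric inequality holds for $T$. Since
$$2m(S)m(T)\le\frac{b+1}{a+1}m(S)^2+\frac{a+1}{b+1}m(T)^2,$$
we obtain $\sum_XW(X)m(S)m(T)\le r\sum_XW(X)(2ab+a+b)$. By (1), $\dot Z\le0$. ∎

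## 3. Localizing triangles

Let $\mathcal T$ be a nonempty finite family of three-element sets whose elements have positive weights $w$. Let $\Gamma$ be the graph of all pairs contained in members of $\mathcal T$, and write $\Gamma(a)$ for the neighborhood of $a$. Put
$$c(a,b)=w\big(\{z:\{a,b,z\}\in\mathcal T\}\big).$$
Suppose that each member of $\mathcal T$ has one *distinguished* ordering $(v,x,y)$. Let $D$ be the minimum of $c(v,x)$ over the distinguished orderings.

**Lemma 3.** There is an absolute constant $C_0\ge1$ with the following property. Let $\kappa\ge2$, and assume:

1. $c(a,b)\ge1$ for every edge $ab$ of $\Gamma$.
2. Whenever $j\ge1$ is an integer and $S,T$ lie in a common ball of radius $2$ in $\Gamma$, with $w(S)\ge e^{-j}$ and $w(T)\le e^j$, some $a\in S$ has $w(\Gamma(a)\cap T)\le\kappa j$.

Then there are a vertex $x$ and sets $S,T\subseteq\Gamma(x)$ such that $w(S)\ge1/24$, both $w(S)$ and $w(T)$ are at most $\kappa^{C_0}$, and
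$$w\big(\{y\in T:(v,x,y)\text{ is distinguished}\}\big)\ge D/24\qquad\text{for every }v\in S.$$

*Proof.* Choose $(x_1,x_2,x_3)$ among all orderings of members of $\mathcal T$, with probability proportional to $w_{x_1}w_{x_2}w_{x_3}$. For $i=4,5$, choose $x_i$ among the vertices $z$ with $\{x_{i-2},x_{i-1},z\}\in\mathcal T$, with probability $w_z/c(x_{i-2},x_{i-1})$.

The tuple $(x_2,x_3,x_4,x_5)$ has the same law as $(x_1,x_2,x_3,x_4)$. This law is invariant under exchanging the two middle entries.

For a random vertex $X$, write $\mathrm H_w(X\mid Y)=\mathrm H(X\mid Y)+\mathbb E\log w_X$. For $i=3,4,5$, let $p_i$ be the conditional law of $x_i$ given $(x_1,x_2)$. Assumption 1 gives $p_i(z)\le w_z$. Hence
$$\ell_i:=\log\frac{w_{x_i}}{p_i(x_i)}\ge0,\qquad h_i:=\mathbb E\ell_i=\mathrm H_w(x_i\mid x_1,x_2)\ge0 .$$
Put $h=h_4$. The Markov property and the symmetries above give
$$\mathrm H_w(x_4\mid x_1,x_2,x_3)=\mathrm H_w(x_5\mid x_1,\dots,x_4)=h_3,$$
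$$\mathrm H_w(x_5\mid x_1,x_2,x_3)=\mathrm H_w(x_5\mid x_2,x_4)=h.$$
In particular $h_3\le h$. In terms of mutual information,
$$h_5-h=\mathrm I(x_3;x_5\mid x_1,x_2)\le \mathrm I(x_3;x_4\mid x_1,x_2)+\mathrm I(x_3;x_5\mid x_1,x_2,x_4)\le2(h-h_3).$$
Therefore $h_5\le3h$.

Given $(x_1,x_2)$, define for $j\ge1$
$$T_j=\{z:p_5(z)\ge e^{-j}w_z\},\qquad S_j=\{a:p_3(a)>0,\ w(\Gamma(a)\cap T_j)>\kappa j\}.$$
Both sets lie within distance $2$ of $x_2$, and $w(T_j)\le e^j$. By assumption 2, $p_3(S_j)\le w(S_j)<e^{-j}$.

Let $j^*$ be the least $j\ge1$ with $x_5\in T_j$ and $x_3\notin S_j$. Then $j^*\le1+\ell_5+\sum_j\mathbf 1_{x_3\in S_j}$, so $\mathbb Ej^*\le3h+2$. Given $x_1,x_2,x_3,j^*$, the vertex $x_5$ lies in $\Gamma(x_3)\cap T_{j^*}$, a set of weight at most $\kappa j^*$. A positive integer random variable with mean $\mu$ has entropy at most $1+\log\mu$. Thus
$$h=\mathrm H_w(x_5\mid x_1,x_2,x_3)\le \mathrm H(j^*)+\mathbb E\log(\kappa j^*)\le1+\log\kappa+2\log(3h+2).$$
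It follows that $24h\le C_0\log\kappa$ for an absolute constant $C_0\ge1$. Put $R=\kappa^{C_0}$.

Let $\mathcal E$ be the event that $(x_3,x_2,x_4)$ is distinguished and $\ell_3,\ell_4\le\log R$. By Markov's inequality, $\mathbb P(\mathcal E)\ge\frac16-\frac2{24}=\frac1{12}$. Fix $(x_1,x_2)$ for which the conditional probability of $\mathcal E$ is at least $1/12$.

Take $x=x_2$ and $T=\{y:p_4(y)\ge w_y/R\}$. Let $S$ be the set of possible values $v$ of $x_3$ for which $\mathbb P(\mathcal E\mid x_1,x_2,x_3=v)\ge1/24$. Then $w(S)\ge p_3(S)\ge1/24$. Every $v\in S$ has $p_3(v)\ge w_v/R$, so $w(S)\le R$. Likewise $w(T)\le R$. Finally, given $x_3=v$, each possible value $y$ of $x_4$ has probability $w_y/c(v,x)$. This gives the last assertion. ∎

## 4. A potential and four moves

Let $K=30C_0+16$. From now on $r_0$ is a sufficiently large absolute constant, and $r\ge r_0$ and $d\ge r^4$ are integers. Set
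$$Q=r^2,\qquad\delta=r^{-K},\qquad\beta=1+2\log(2r/\delta),\qquad\varepsilon=d^{-4}.$$
Thus $\beta=O(\log r)$ and $4\le\beta\le Q$.

Let $G$ have maximum degree at most $d$ and clique number at most $r$. Suppose that its vertices are partitioned into $Q$ *blocks*. An edge is *inner* if it lies within a block, and *crossing* otherwise. Distances are measured in $G$. A ball of radius $\rho$ has at most $d^{\rho+1}$ vertices.

A *state* consists of a set $A\subseteq V(G)$ of *active* vertices, a system $(\lambda,B)$ on $A$ with positive activities, and weights $w\in[0,1/2]^A$. We require the following.

* Each pair in $A$ is *hard* ($B=0$), *free* ($B=1$) or *soft* ($\frac\delta{2r}\le B\le1-\frac\delta2$).
* Hard pairs are edges of $G$. Soft pairs are at distance at most $10$.
* Within a block, edges are hard and non-edges are free.

Define $J_{uu}=0$ and, for distinct active vertices,
$$J_{uv}=\begin{cases}Q&\text{if $uv$ is an inner edge},\\ \beta&\text{if $uv$ is a hard crossing edge},\\ 2\log(1/B_{uv})&\text{otherwise}.\end{cases}$$
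Every nonzero value of $J$ lies in $[\delta,Q]$. Write
$$d_J(v)=\sum_{u\in A}J_{uv}w_u,\qquad e_J(S)=\sum_{\{u,v\}\subseteq S}J_{uv}w_uw_v .$$
Let $N_h(v)$ be the set of active vertices that form a hard pair with $v$. The *potential* of the state is
$$F=\sum_{v\in A}w_v\log\frac{\lambda_v}{w_v}-e_J(A)-\frac{|A|}{d^2},$$
where terms with $w_v=0$ are zero. Clearly $F\le|A|$.

If an operation produces weights above $1/2$, we lower them to $1/2$. This cannot decrease $F$, because $t\log(\lambda/t)$ is decreasing for $t\ge1/2$.

For active $z$, let $\mathcal B(z)$ be the set of active vertices within distance $5$ of $z$. The *moves at $z$* are as follows.

1. **Discard.** Remove from $A$ a vertex of $\mathcal B(z)$ of weight less than $d^{-3}$. This increases $F$ by at least $d^{-2}-3d^{-3}\log d\ge\varepsilon$.
2. **Reweight.** Change $w$ on $\mathcal B(z)$. This is allowed if $F$ increases by at least $\varepsilon$.
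3. **Soften.** Soften $(S,T)$, where $S,T\subseteq\mathcal B(z)$ lie in two different blocks. This is allowed if $F$ increases by at least $\varepsilon$.
4. **Select.** This is allowed if $e_J(N_h(z))\le\frac14(1+d_J(z))$. The selection *succeeds* with probability $w_z$. On success, remove $z$ and $N_h(z)$ from $A$, and multiply each remaining $\lambda_u$ by $B_{uz}$. On failure, remove $z$ from $A$, and divide $w_u$ by $1-w_z$ for each $u\in N_h(z)$.

Each move produces a state. Its availability and its effect involve only the state within distance $15$ of $z$.

**Lemma 4.** For an allowed selection at $z$, let $p=w_z$, and let $F_1,F_0$ be the potentials after success and failure. Writing $\mathrm H(p)$ for binary entropy,
$$\mathrm H(p)+p\log\lambda_z+pF_1+(1-p)F_0\ge F+\varepsilon .$$

*Proof.* We may ignore the lowering of weights. Then every weight other than $w_z$ is preserved in expectation, counting removed vertices as having weight zero. A product $w_uw_v$ with $u,v\ne z$ is also preserved in expectation, unless both vertices lie in $N_h(z)$. In that case its expectation is multiplied by $1/(1-p)$. So the left side minus $F$ is at least
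$$d^{-2}+\big(1-p-w(N_h(z))\big)\log\frac1{1-p}-\frac p2\sum_{u\notin N_h(z)}J_{uz}w_u+p\,d_J(z)-\frac p{1-p}e_J(N_h(z)).$$
We have $p\le1/2$ and $p\le\log\frac1{1-p}\le2p$. Also $J\ge4$ on hard pairs. The expression is therefore at least
$$d^{-2}+p\big(\tfrac12+\tfrac12d_J(z)-2e_J(N_h(z))\big)\ge\varepsilon.\qquad∎$$

Call an active vertex *stuck* if no move is available at it.

**Lemma 5.** Let $z$ be stuck and $R\ge r$. If $S,T\subseteq\mathcal B(z)$ satisfy $w(S)\ge1/R$ and $w(T)\le R$, then
$$\min_{x\in S}\sum_{y\in T}J_{xy}w_y\le7r\log R .$$

*Proof.* All weights in $\mathcal B(z)$ are at least $d^{-3}$. Replacing them by arbitrary nonnegative numbers increases $F$ by less than $\varepsilon$.

Put $a_u=\log(\lambda_u/w_u)-1-d_J(u)$ and $\varphi(s)=(1+s)\log(1+s)-s$. If $g\ge-w$ is supported on $\mathcal B(z)$, then
$$F(w+g)-F(w)=\sum_ua_ug_u-\sum_uw_u\varphi(g_u/w_u)-\frac12\sum_{u,v}J_{uv}g_ug_v,\tag{2}$$
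with all sums over $\mathcal B(z)$. Multiplying a single weight $w_u$ by $e^{a_u}$ increases $F$ by $w_u(e^{a_u}-1-a_u)$. Hence $|a_u|\le1$ on $\mathcal B(z)$.

Start with the heaviest intersection of $S$ with a block. It has weight at least $1/(QR)\ge R^{-3}$. While some vertex of the current set is adjacent to more than an $R^{-6}$ fraction of its weight, replace the set by the neighborhood of that vertex within it. This happens at most $r-1$ times, since the chosen vertices together with any remaining vertex form a clique. The final set $S_0$ satisfies
$$w(S_0)\ge R^{3-6r},\qquad e_J(S_0)\le\tfrac12QR^{-6}w(S_0)^2.$$

Put $t=R^4$ and $\zeta=t/w(S_0)\le R^{6r+1}$. Apply (2) to $g=\zeta w\mathbf 1_{S_0}-w\mathbf 1_T$, and let $M$ be the minimum in the statement. We estimate the three terms.

* The linear term is at least $-t-R\ge-2t$.
* The function $\varphi$ is convex, with $\varphi(-1)=1$ and $\varphi(\zeta)\le\zeta\log(1+\zeta)$. So the second sum is at most $t\log(1+\zeta)+R$, even if $S_0$ meets $T$.
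* The quadratic term, including its sign, is at least $tM-\zeta^2e_J(S_0)-e_J(T)\ge tM-t$.

Thus $t\big(M-4-\log(1+\zeta)\big)<\varepsilon$, and so $M\le5+\log(1+\zeta)\le7r\log R$. ∎

**Lemma 6.** In every state, at least $|A|/d^{20}$ active vertices are not stuck.

*Proof.* Suppose otherwise, and let $A'$ be the set of stuck vertices. Every active $v$ has $w_vd_J(v)\le Qd^{11}\le d^{12}$, and every stuck vertex has weight at least $d^{-3}$. Hence $\sum_{v\in A\setminus A'}w_vd_J(v)\le w(A')$. No stuck vertex can be selected, so
$$\sum_{v\in A'}w_v\,e_J(N_h(v))>\frac14\sum_{v\in A'}w_v(1+d_J(v))\ge\frac12e_J(A).\tag{3}$$

*Choosing a family of triples.* A *wedge* consists of a stuck vertex $v$ and a pair $\{x,y\}\subseteq N_h(v)$ with $J_{xy}>0$. Its *mass* is $J_{xy}w_vw_xw_y$. The left side of (3) is the total mass of all wedges. Order each wedge as $(v,x,y)$ so that $vy$ is crossing whenever at least one of $vx,vy$ is crossing. There are three classes:

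* (a) $vx$ and $vy$ are inner, and hence so is $xy$;
* (b) $vy$ is crossing and $J_{xy}<1/Q$;
* (c) $vy$ is crossing and $J_{xy}\ge1/Q$.

Keep the class of largest mass. On each three-element set, keep only a heaviest wedge of that class. The remaining mass exceeds $e_J(A)/18$.

Now, whenever the remaining wedges containing a pair $\{a,b\}$ have positive total mass less than $J_{ab}w_aw_b/18$, delete them. Each pair is used at most once, so at most $e_J(A)/18$ is deleted. We obtain a nonempty family $\mathcal T$ of triples with distinguished orderings. In the notation of Section 3, every edge $ab$ of $\Gamma$ satisfies
$$c(a,b)\ge\frac{J_{ab}}{18Q}\ \text{ in cases (a) and (c)},\qquad c(a,b)\ge\frac{QJ_{ab}}{18}\ \text{ in case (b)}.\tag{4}$$

*Applying Lemma 3.* Put $\sigma=r^{-5}$ in cases (a) and (c), and $\sigma=\delta$ in case (b). Every edge $ab$ of $\Gamma$ then has $J_{ab}\ge\sigma$ and $c(a,b)\ge\sigma$.

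We apply Lemma 3 with weights $w/\sigma$ and $\kappa=\sigma^{-3}$. Assumption 1 holds. For assumption 2, each vertex of $\Gamma$ is within distance $1$ of a stuck vertex in $G$, and the ends of each edge of $\Gamma$ are within distance $2$ in $G$. So a ball of radius $2$ in $\Gamma$ lies in $\mathcal B(z)$ for some stuck $z$. Lemma 5 with $R=e^j/\sigma$ gives $a\in S$ with
$$\frac{w(\Gamma(a)\cap T)}\sigma\le\frac{7r\,(j+\log(1/\sigma))}{\sigma^2}\le\sigma^{-3}j,$$
as required.

Put $R=\sigma^{-3C_0}$. Lemma 3 gives sets $S,T\subseteq\mathcal B(z)$, for some stuck $z$, with
$$1/R\le\sigma/24\le w(S)\le R,\qquad w(T)\le R .$$
Let $D$ be the minimum of $c(v,x)$ in the original weights $w$. Each $v\in S$ is joined by hard edges to a subset of $T$ of weight at least $D/24$. These edges are inner in case (a) and crossing in cases (b) and (c).

*Cases (a) and (b).* By (4), $D\ge1/18$ in case (a) and $D\ge Q/18$ in case (b). In both cases every $v\in S$ has
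$$\sum_{y\in T}J_{vy}w_y\ge Q/432=r^2/432 .$$
But $7r\log R\le21C_0K\,r\log r$. This contradicts Lemma 5, since $r\ge r_0$.

*Case (c).* Here $R=r^{15C_0}$. The sum of $w_vw_y$ over hard crossing pairs $(v,y)\in S\times T$ is at least $(\sigma/24)^2$. By restricting $S$ and $T$ to two suitable different blocks, we keep this sum at least $(\sigma/24Q)^2\ge r^{-15}$.

Soften the restricted pair. On its hard pairs, $J$ decreases from $\beta$ to $\beta-1$. On its other pairs, $J$ increases by at most $4\delta$. Each affected $\log\lambda_v$ decreases by at most $2\delta$. Hence $F$ increases by at least
$$r^{-15}-8\delta R^2=r^{-15}-8r^{-16}\ge r^{-16}\ge\varepsilon .$$
This contradicts the assumption that $z$ is stuck. ∎

## 5. A local algorithm

A *local rule of radius $\rho$* gives the vertices independent, identically distributed labels. It then decides whether to output a vertex using only the isomorphism type of the labeled ball of radius $\rho$ rooted at that vertex.

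**Proposition 7.** There is an absolute constant $c_1>0$ with the following property. For $r\ge r_0$ and $d\ge r^4$, there is a local rule of radius $d^{92}$ which, on every $n$-vertex graph of maximum degree at most $d$ and clique number at most $r$, outputs an independent set $X$ with
$$\mathbb E|X|\ge c_1\frac{n\log d}{d\log r}.$$

*Proof.* **Initial state.** The label of a vertex consists of three independent parts: a uniform block in $[Q]$, a uniform *time* in $[d^{33}]$, and a seed for later random choices. A vertex is initially active unless another vertex within distance $30$ has the same time. So it is inactive with probability at most $d^{-2}$.

On the active vertices, let all activities be $1$, all edges be hard, and all non-edges be free. Let all weights equal
$$w_0=\frac{\log d}{4\beta d}.$$
Note that $d^{-3/2}\le w_0\le d^{-1/2}$. An edge is inner with probability $1/Q$, so its expected $J$-value is at most $1+\beta\le2\beta$. The initial potential therefore satisfies
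$$\mathbb EF_{\rm init}\ge\tfrac12(1-d^{-2})nw_0\log d-nd\beta w_0^2-nd^{-2}\ge\tfrac15nw_0\log d.\tag{5}$$

**Forward pass.** Perform $d^{58}$ sweeps. Each sweep runs through the times in increasing order. At its time, an active vertex makes one move if a move is available.

The move is chosen by a fixed rule from the graph, blocks, times and state within distance $15$. The active vertices there have distinct times, so this rule can be made invariant under isomorphisms. Simultaneous moves involve disjoint balls. We may therefore treat them as consecutive in the analysis.

**Backward pass.** Start with $X=\varnothing$ and go through the moves in reverse order.

* At a successful selection of $z$, add $z$ to $X$.
* At a softening of $(S,T)$, keep $X\setminus(S\cup T)$ and resample $X\cap(S\cup T)$. Use probabilities proportional to $W(X)$, where $W$ is the weight in the state *before* the softening.
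* At any other move, do nothing.

Inductively, $X$ is a set of active vertices and has positive weight in the state to which we have returned. In particular, the output is independent in $G$. There are $2d^{91}$ rounds in all, and each transmits information over distance at most $30$. So this is a local rule of radius $d^{92}$.

**Entropy of the output.** Condition on the blocks, the times, and the forward history up to some step. Let $F$ and $W$ refer to the state at that step. Let $X$ be the random set held when the backward pass returns to that step, and put $\Phi=\mathrm H(X)+\mathbb E\log W(X)$. We claim that
$$\Phi\ge F+\mathbb E\big[\varepsilon\cdot(\text{number of remaining moves})-F_{\rm final}\big].\tag{6}$$
At the last step both sides are zero. We use backward induction.

A discard or reweighting leaves $\Phi$ unchanged and increases $F$ by at least $\varepsilon$.

At a selection of $z$, the set $X$ determines whether the selection succeeded. Hence
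$$\Phi=\mathrm H(p)+p\log\lambda_z+p\Phi_1+(1-p)\Phi_0,$$
where $\Phi_1,\Phi_0$ are the values after success and failure. Lemma 4 completes this case.

At a softening, let $Y=X\setminus(S\cup T)$. The resampling does not change $Y$, and the softening does not change $W(Y)$. Let $Z_Y$ be the partition function of the system on $S\cup T$ with activities $\lambda_u\prod_{y\in Y}B_{uy}$. Let $Z_Y'$ be its softened version. By Gibbs' inequality and Lemma 2,
$$\Phi_{\rm after}\le \mathrm H(Y)+\mathbb E\log\big(W(Y)Z'_Y\big)\le \mathrm H(Y)+\mathbb E\log\big(W(Y)Z_Y\big)=\Phi_{\rm before}.$$
The softening increases $F$ by at least $\varepsilon$, so (6) follows.

Let $\bar H$ be the conditional entropy of the output given the blocks and times. Initially $W=1$ on independent sets. So (5) and (6) give
$$\bar H\ge\tfrac15nw_0\log d+\varepsilon\,\mathbb E(\text{number of moves})-\mathbb E|A_{\rm final}|.\tag{7}$$
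As $\bar H\le n$, the expected number of moves is at most $2nd^4$.

Suppose that an active vertex is not stuck at the start of a sweep. During the sweep, either it moves or another vertex within distance $30$ moves. By Lemma 6, each sweep therefore contains at least $|A_{\rm final}|/d^{51}$ moves. Hence $d^7\,\mathbb E|A_{\rm final}|\le2nd^4$, and so $\mathbb E|A_{\rm final}|\le nd^{-2}$.

Gibbs' inequality with weights $d^{-2|X|}$ gives $\bar H\le2\log d\cdot\mathbb E|X|+nd^{-2}$. Together with (7), this yields $\mathbb E|X|\ge nw_0/20$. Since $\beta=O(\log r)$, the proposition follows. ∎

## 6. A guarantee at every vertex

**Proposition 8.** There is an absolute constant $0<c_2\le1$ with the following property. Let $r\ge r_0$, $d\ge r^4$ and
$$p=c_2\frac{\log d}{d\log r}.$$
Let $G=(V,E)$ have clique number at most $r$. Let $\pi\in[0,1]^V$ satisfy $\pi(N(v))\le d$ for all $v$. Then there is a random independent set $I$, determined by independent random variables attached to the vertices, such that for every $v$:

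1. $\mathbb P(v\in I)=p\pi_v$;
2. $\mathbb E|I\cap N(v)|^2\le2d\,\pi(N(v))$;
3. whether $v\in I$ depends only on the variables within distance $d^{93}$ of $v$.

*Proof.* Take $c_2=\min(1,c_1/192)$. Fix a large integer $L$. For each $t\in[0,L]^V$ we construct a random independent set.

Round each $t_v$ independently to $j_v\in\{\lfloor t_v\rfloor,\lceil t_v\rceil\}$ with mean $t_v$, and put $\theta_v=2^{j_v}$. Independently put each $v$ into a set $U$ with probability $\pi_v$. Define
$$U'=\{v\in U:|N(v)\cap U|\le2d\},\qquad U''=\{v\in U':\theta(N(v)\cap U')\le4d\theta_v\}.$$
Markov's inequality gives $\mathbb P(v\in U')\ge\pi_v/2$. Also $\sum_{v\in U'}\theta(N(v)\cap U')\le2d\,\theta(U')$, so $\theta(U'')\ge\theta(U')/2$.

Form a graph $G^*$ whose vertices are the pairs $(v,s)$ with $v\in U''$ and $s\in\{0,1\}^{j_v}$. Join $(u,s)$ and $(v,s')$ if $uv\in E$ and one of $s,s'$ is a prefix of the other. This graph has $\theta(U'')$ vertices and clique number at most $r$. The degree of $(v,s)$ is
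$$\sum_{u\in N(v)\cap U''}\max(1,\theta_u/\theta_v)\le6d .$$

Run the rule of Proposition 7 on $G^*$ with degree parameter $6d$. Its output $X$ has expected size at least $32p\,\theta(U'')$. Put
$$I=\{v\in U'':(v,00\cdots0)\in X\}.$$
This set is independent in $G$.

Adding a fixed string of length $L$ modulo $2$, truncated to the appropriate length at each vertex, is an automorphism of $G^*$. So all copies of $v$ are equally likely to lie in $X$. Given $U$ and $j$, we therefore have $\mathbb E\,\theta(I)=\mathbb E|X|\ge16p\,\theta(U')$.

Let $\phi_v(t)=\mathbb P(v\in I)$. This is continuous in $t$, since it is the multilinear interpolation of its values at integer points. As $\theta_v$ is within a factor $2$ of $2^{t_v}$,
$$\sum_v2^{t_v}\phi_v(t)\ge2p\sum_v2^{t_v}\pi_v.\tag{8}$$

By Brouwer's theorem, the map
$$t\mapsto\Big(\min\big\{L,\max\{0,\ t_v+p\pi_v-\phi_v(t)\}\big\}\Big)_{v\in V}$$
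has a fixed point $t$. At this point, $t_v>0$ implies $\phi_v\le p\pi_v$, and $t_v<L$ implies $\phi_v\ge p\pi_v$.

The first implication bounds the left side of (8) by $|V|+p\sum_v2^{t_v}\pi_v$. Hence $p\sum_v2^{t_v}\pi_v\le|V|$. If $L$ was chosen large enough, this forces $t_v<L$ whenever $\pi_v>0$. Thus $\phi_v\ge p\pi_v$ for every $v$.

Fix this $t$, and delete vertices from $I$ independently so that equality holds. This gives property 1. Since $I\subseteq U$, we have $\mathbb E|I\cap N(v)|^2\le\pi(N(v))+\pi(N(v))^2$, which gives property 2. For property 3, attach to each vertex its own random choices and the labels of all its possible copies. The dependence radius is at most $(6d)^{92}+2\le d^{93}$. ∎

## 7. A local lemma that can be iterated

Let $\mathcal D$ be a finite graph, with closed neighborhoods $N[i]$. For $x\in[0,\infty)^{V(\mathcal D)}$ and $S\subseteq V(\mathcal D)$, put
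$$q_S(x)=\sum_{P\subseteq S\text{ independent}}\ \prod_{i\in P}(-x_i).$$
Then
$$q_S=q_{S-i}-x_i\,q_{S\setminus N[i]}\qquad(i\in S).\tag{9}$$
Call $x$ *safe* if $q_S(x)>0$ for all $S$. This is Shearer's condition. A safe vector has all its coordinates less than $1$.

If $\mathcal D$ has maximum degree at most $M\ge1$ and all $x_i\le1/(4M)$, then $x$ is safe. Indeed, $q_S\ge(1-\frac1{2M})q_{S-i}>0$ by induction on $|S|$. The induction hypothesis gives $q_{S\setminus N[i]}\le2q_{S-i}$, and then (9) applies.

**Lemma 9.** Let $x$ be safe. Let $X$ be a nonnegative random vector such that, for each $i$, $\mathbb EX_i\le x_i$ and $X_i$ is independent of the family $(X_j)_{j\notin N[i]}$. Then $X$ is safe with positive probability.

*Proof.* Put $\bar q_S(y)=q_S(y)$ if $q_P(y)>0$ for all $P\subseteq S$, and $\bar q_S(y)=0$ otherwise. By (9), $0\le\bar q_S\le1$. We claim that for every $y\ge0$ and $i\in S$,
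$$\bar q_S(y)\ge\bar q_{S-i}(y)-y_i\,\bar q_{S\setminus N[i]}(y).\tag{10}$$

This is clear if $\bar q_{S-i}(y)=0$. Otherwise the right side equals $q_S(y)$, and we may assume that $q_S(y)>0$. Increase the $i$th coordinate from $0$ to $y_i$. Along the way $q_S$ decreases, so it stays positive. Initially all $q_P$ with $P\subseteq S$ are positive.

Suppose that some $q_P$ vanishes along the way. At the first such moment all these polynomials are nonnegative. Repeated use of (9) then gives $q_S\le q_P=0$, a contradiction. So $\bar q_S(y)=q_S(y)$, which proves (10).

Let $f(S)=\mathbb E\bar q_S(X)$. By (10) and independence,
$$f(S)\ge f(S-i)-x_if(S\setminus N[i]).$$
We show by induction on $|S|$ that $\gamma(S)=f(S)/q_S(x)$ satisfies $\gamma(S)\ge\gamma(S-i)$. The induction hypothesis gives $\gamma(S\setminus N[i])\le\gamma(S-i)$. Hence
$$f(S)\ge\gamma(S-i)\big(q_{S-i}(x)-x_iq_{S\setminus N[i]}(x)\big)=\gamma(S-i)\,q_S(x).$$
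Since $\gamma(\varnothing)=1$, we conclude that $f(V(\mathcal D))>0$. ∎

## 8. Proof of Theorem 1(a)

Put $r=\max(\omega,r_0)$ and $d=\lfloor\Delta^{1/200}\rfloor$. Let $p=c_2\log d/(d\log r)$ and $k=pd$.

If $d<r^4$ or $k<2$, then $\log\Delta=O(\log\omega)$, and the greedy bound $\Delta+1$ suffices. So assume that $d\ge r^4$ and $k\ge2$. Then $k=\Theta(\log\Delta/\log\omega)$ and $k\le\log d$. We show that any lists of size greater than $26\Delta/k$ admit a coloring.

Let $m$ be the least integer with $4^m\ge k$. Then $3m\le4^m\le d$. For $0\le s<m$, put
$$\pi^{(s)}=\frac{2^sd}{4\Delta}\le1,\qquad n_s=\Big\lceil\frac2{p\pi^{(s)}}\Big\rceil\le\frac3{p\pi^{(s)}} .$$
Each vertex starts in stage $0$. It moves from stage $s$ to stage $s+1$ after $n_s$ failed *attempts* in stage $s$. Vertices in stage $m$ are *urgent*. We will maintain the following invariant:

$$\text{for all $z$ and $s$, at most $2\Delta4^{-s}$ neighbors of $z$ have ever reached stage $s$.}\tag{11}$$

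**The process.** Go through all colors in a fixed order. For each color, consider the uncolored vertices whose lists contain it.

1. Give the color to a maximal independent set of the urgent ones.
2. Each non-urgent one with no neighbor in that set makes an attempt. Put $\pi_v=\pi^{(s)}$ for an attempting vertex in stage $s$, and $\pi_v=0$ for all other vertices. Give the color to an outcome of the random set $I$ from Proposition 8. We specify the outcome below.

Proposition 8 applies because (11) gives
$$\pi(N(z))\le\sum_s2\Delta4^{-s}\pi^{(s)}\le d .$$

The resulting partial coloring is proper. Suppose that (11) holds throughout and that a vertex remains uncolored. Each color in its list was either used for a failed attempt or given to an urgent neighbor. There are at most $\sum_sn_s\le24\Delta/k$ colors of the first kind. There are at most $2\Delta4^{-m}\le2\Delta/k$ of the second kind. This contradicts the list size. It therefore remains to choose the outcomes so that (11) is preserved.

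**Preserving the invariant.** For a vertex $u$ and $1\le s\le m$, define $Y_{u,s}$ as follows.

* It is $1$ if $u$ has reached stage $s$.
* It is $0$ if $u$ was colored before reaching stage $s$.
* Otherwise, it is the product of the failure probabilities $1-p\pi^{(s')}$ over all attempts that $u$ must still fail to reach stage $s$. Here $s'$ is the stage of the attempt.

Initially $Y_{u,s}\le e^{-2s}\le4^{-s}$.

Fix the history before some color. Step 1 does not change any $Y_{u,s}$. In step 2, $Y_{u,s}$ changes by $\gamma_u(p\pi_u-\mathbf 1_{u\in I})$, for some $\gamma_u\in[0,1]$ that does not depend on $I$. By Proposition 8, the change $\xi$ in $\sum_{u\in N(z)}Y_{u,s}$ satisfies
$$\mathbb E\xi=0,\qquad\xi\le d,\qquad\mathbb E\xi^2\le2d\,\pi(N(z)).$$
Put $\tau=d^{-5}$. Since $e^y\le1+y+y^2$ for $y\le1$,
$$\mathbb Ee^{\tau\xi}\le\exp\big(2d\tau^2\pi(N(z))\big).\tag{12}$$

Let $P_z$ be the sum of $\pi(N(z))$ over the colors processed so far. Since $p\ge1/d$, we always have
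$$P_z\le\Delta\sum_sn_s\pi^{(s)}\le3m\Delta/p\le\Delta d^2 .$$
For each vertex $z$ and $1\le s\le m$, define
$$x_{z,s}=\exp\Big(\tau\sum_{u\in N(z)}Y_{u,s}-2\tau\Delta4^{-s}+2d\tau^2(\Delta d^2-P_z)\Big).$$
If all $x_{z,s}<1$, then (11) holds. By (12), processing a color does not increase any $x_{z,s}$ in expectation.

Let $\mathcal D$ join distinct pairs $(z,s)$ and $(z',s')$ whenever $z$ and $z'$ are at distance at most $2d^{93}+2$. Since $\log\Delta\le201\log d$, the maximum degree of $\mathcal D$ is at most
$$m\Delta^{2d^{93}+3}\le\exp(d^{94}).$$
Initially
$$\log x_{z,s}\le\tau\Delta(2d^{-2}-4^{-s})\le-\Delta/d^7\le-d^{193}.$$
So the initial vector $x$ is safe.

Suppose that $x$ is safe before some color. Then (11) holds, so the random set $I$ is defined. With the history fixed, the next value of $x_{z,s}$ depends only on $I\cap N(z)$. Property 3 of Proposition 8 gives the independence required by Lemma 9. Some outcome of $I$ therefore keeps $x$ safe, and we choose such an outcome. By induction, (11) holds throughout. ∎

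## 9. Proof of Theorem 1(b)

We use the familiar device of placing random multipartite graphs on the lines of a geometry. Put
$$D=\Big\lceil\frac{4\log\Delta}{\log\omega}\Big\rceil\le\frac{5\log\Delta}{\log\omega},\qquad s=\lfloor\Delta/D\rfloor+1 .$$
The vertex set is $[s]^D$. Independently for each axis-parallel line, assign its points independent uniform labels in $[\omega]$. Join two points of the line if their labels differ.

The maximum degree is at most $D(s-1)\le\Delta$. Every clique lies in a single line, so the clique number is at most $\omega$.

Fix a set of $a=2s^{D-1}$ points. It is independent only if, on each line, all its points have the same label. There are $s^{D-1}$ lines in each direction, so this has probability at most
$$\omega^{-D(a-s^{D-1})}=\omega^{-Da/2}\le\Delta^{-2a}.$$
The number of such sets is at most $(es/2)^a<\Delta^{2a}$. Hence some outcome has $\alpha<a$. For that graph,
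$$\frac{|V|}{\alpha}>\frac s2>\frac\Delta{2D}\ge\frac{\Delta\log\omega}{10\log\Delta}.\qquad∎$$

## References

[A] N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, *Random Structures Algorithms* 9 (1996).

[AEKS] M. Ajtai, P. Erdős, J. Komlós, E. Szemerédi, On Turán's theorem for sparse graphs, *Combinatorica* 1 (1981).

[AKS] N. Alon, M. Krivelevich, B. Sudakov, Coloring graphs with sparse neighborhoods, *J. Combin. Theory Ser. B* 77 (1999).

[B] A. Bernshteyn, The Johansson–Molloy theorem for DP-coloring, *Random Structures Algorithms* 54 (2019).

[BGG] N. Bansal, A. Gupta, G. Guruganesh, On the Lovász theta function for independent sets in sparse graphs, *Proc. STOC* (2015).

[BKNP] M. Bonamy, T. Kelly, P. Nelson, L. Postle, Bounding χ by a fraction of Δ for graphs without large cliques, arXiv:1803.01051.

[D] E. Davies, Random independent sets and local sparsity, arXiv:2609.04654.

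[DDMNS] E. Davies, A. Dhawan, A. Methuku, H. Nguyen, J. Seo, Fractional colorings of $K_r$-free graphs with local demands, arXiv:2611.04297.

[HV] N. Harvey, J. Vondrák, Short proofs for generalizations of the Lovász Local Lemma: Shearer's condition and cluster expansion, arXiv:1711.06797.

[J] A. Johansson, *Asymptotic choice number for triangle free graphs* and *The choice number of sparse graphs*, manuscripts (1996).

[K] Kang, preprint (2026); result quoted from [DDMNS].

[M] M. Molloy, The list chromatic number of graphs with small clique number, *J. Combin. Theory Ser. B* 134 (2019).

[MS] T. Motzkin, E. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).

[O] OpenAI, A logarithmic independence bound for clique-free graphs, preprint (2026); see also the account in [DDMNS].

[S] J. Shearer, On a problem of Spencer, *Combinatorica* 5 (1985).
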